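# Decomposition of Polynomials with Prescribed Degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper deals with functional decompositions $f=g\circ h$ in which the degree of $h$ is given in advance. First it is shown that a rational function has only $m^{O(1)}$ indecomposable left components of degree $m$, apart from subadditive ones. From this an algorithm is derived which finds and counts the decompositions with given degrees in polynomial time over every finite field, the wild case included. Finally it is proven that, under the Exponential Time Hypothesis, the counting problem for three components needs quasi-polynomial time.

## 1. Introduction

Two polynomials of degrees $n/d$ and $d$ compose to a polynomial of degree $n$. The *bidecomposition problem* asks for the way back: given $f$ and $d$, is $f=g\circ h$ with $\deg h=d$? In the tame case, where the characteristic $p$ does not divide $n/d$, it was solved in polynomial time by Kozen & Landau (1989). The wild case was taken up by Giesbrecht (1988) and von zur Gathen (1990), who obtained partial solutions.

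Following Zippel (1991), Blankertz (2011, 2014) computed in polynomial time all decompositions with indecomposable $h$. Allem, Capaverde, van Hoeij & Szutkoski (2017) list all right components at polynomial cost per component. But there may be $n^{\Omega(\log n)}$ of these, so for prescribed $d$ both methods give only quasi-polynomial time. Polynomial time is known for additive polynomials (Giesbrecht 1998), and the method carries over to subadditive ones (Coulter, Havas & Henderson 2004). Von zur Gathen, Giesbrecht & Ziegler (2021) ask for the *number* of solutions, and determine it for additive polynomials.

Here both problems are solved for all polynomials and all rational functions over finite fields.

Section 2 introduces the basic notions. In Section 3 it is proven that a rational function of any degree has at most $m^C$ indecomposable left components of degree $m$ that are not subadditive, where $C$ is an absolute constant (Theorem 3.1). Like the proofs of Ritt's second Theorem by Dorey & Whaples (1974) and Zannier (1993), the argument studies the ramification of composita of genus zero. The new point is to average over many composita at once. Over $\mathbb C$, Pakovich (2018) showed that a rational function with arbitrarily large irreducible fibre products of genus zero has a Galois closure of genus at most one. The same condition appears in our proof.

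In Section 4 it is deduced that every right component is a subadditive polynomial in one of $n^{O(1)}$ explicit functions (Theorem 4.1). This gives the main result: **bidecompositions with given degrees over $\mathbb F_q$ can be found and counted in time $(n\log q)^{O(1)}$** (Theorem 4.2). It also follows that a rational function has only polynomially many decompositions in characteristic zero, and only polynomially many right components over a fixed finite field. The exponents are large, and no attempt is made to optimize them.

Section 5 shows that two components are the limit for counting. For three components time $n^{(\log n)^{1-o(1)}}$ is necessary, unless the Exponential Time Hypothesis fails (Theorem 5.1).

## 2. Decompositions

Let $F$ be a perfect field of characteristic $p\ge0$, let $k$ be its algebraic closure, and let $f\in F(x)$ have degree $n\geq 2$.

**Definition 2.1.** A *decomposition* of $f$ is a tuple $(g_1,\dots,g_r)$ of rational functions over $F$ with $f=g_1\circ\dots\circ g_r$. We identify decompositions that differ by inserting $\lambda^{-1}\circ\lambda$ between components, where $\lambda\in F(x)$ has degree one. In a decomposition $(g,h)$ we call $g$ a *left* and $h$ a *right component*.

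Put $L=k(x)$ and $K=k(f)$. A *subfield* always means a field between $K$ and $L$. It is *defined over $F$* if it is stable under the action of $\mathrm{Gal}(k/F)$ on coefficients. By Lüroth's Theorem, $h\mapsto k(h)$ identifies right components with subfields defined over $F$, and decompositions correspond to chains of such subfields. If $f$ is a polynomial, all components can be taken to be polynomials (Fried & MacRae 1969).

Suppose that $f=\tilde f^{\,p^a}$ with $\tilde f'\ne0$. A right component has the form $\tilde h^{p^b}$ with $\tilde h'\neq0$ and $b\le a$. Then $\tilde f$ is both separable and purely inseparable over $F(\tilde h)$, so $\tilde h$ is a right component of $\tilde f$. The converse is clear. Hence we assume $f'\ne0$ from now on.

For a factor $\Psi\in L[X]$ of the numerator of $f(X)-f(x)$ put
$$P_\Psi=\{u\in L: u(\beta)=u(x)\text{ for all roots }\beta\text{ of }\Psi\}.$$
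For irreducible $\Psi$ these are the *principal subfields* of van Hoeij, Klüners & Novocin (2013). The following is known, compare Allem et al. (2017).

**Lemma 2.2.** *Given factors $\Psi_i\in F(x)[X]$, a generator of $E=\bigcap P_{\Psi_i}$ can be computed with polynomially many operations in $F$. The same holds for a compositum of subfields with given generators in $F(x)$.*

*Proof.* Let $f_2$ be the denominator of $f$. For polynomials $w$ of degree at most $n$, the condition $w/f_2\in E$ is linear. Its solutions form the Riemann–Roch space of the pole divisor of $f$ in $E$, which generates $E$. Given generators $u_j$ of a subfield, the monic gcd of the numerators of the $u_j(X)-u_j(x)$ is the minimal polynomial of $x$ over it. Any non-constant coefficient of this polynomial generates the subfield. ∎

For a finite additive subgroup $V\subset k$, the polynomial $a_V=\prod_{v\in V}(x-v)$ is additive. Let $e$ be prime to $p>0$, let $\mu_e\subset k$ be the group of $e$th roots of unity, and put $\mathbb F_Q=\mathbb F_p(\mu_e)$. If $V$ is an $\mathbb F_Q$-space, there is a polynomial $\ell_V$ with
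$$\ell_V(x^e)=a_V(x)^e .$$
These are the *subadditive* polynomials of Cohen (1990).

**Definition 2.3.** An extension $B/E$ is *subadditive* if $B=k(z^e)$ and $E=k(a_V(z)^e)$ for some $z$, $e$ and $V$ as above. Its *rank* is $\dim_{\mathbb F_Q}V$. In every characteristic, the trivial extension and the polynomial $x$ count as subadditive.

Let $V\ne0$ and $s=a_V(z)$. Then $B/E$ has degree $|V|$. Its Galois closure is $k(z)$, with the group $V\rtimes\mu_e$ of maps $z\mapsto\zeta z+v$. Each of these maps with $\zeta\ne1$ has its finite fixed point in $V$. Hence a subgroup meeting $V$ trivially is conjugate to a subgroup of $\mu_e$, and the subgroups of $p$-power index are the stabilizers of the affine $\mathbb F_Q$-subspaces of $V$.

At most two places of $E$ ramify in $k(z)$. The pole $\infty$ of $s^e$ is totally ramified. Its ramification groups in the upper numbering equal $V$ for $0<v\le 1/e$ and are trivial afterwards. The zero $0$ of $s^e$ has ramification index $e$.

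We call $(e,\infty,0)$ the *type* of $B/E$, omitting $0$ if $e=1$. The type is determined by the Galois closure. It determines $s$ up to an affine map, which is linear if $e>1$. After affine changes of the variables $z$, all extensions of one type can therefore be written with the same $s$.

**Lemma 2.4.** *Let $B/E$ be as in Definition 2.3.*

1. *Its intermediate fields are the $E_W=k(a_W(z)^e)$ for the subspaces $W\subseteq V$. Both $B/E_W$ and $E_W/E$ are subadditive.*
2. *If $W\neq0$ and $B'/E_W$ is subadditive of the same type as $B/E_W$, then $B'/E$ is subadditive of the same type as $B/E$.*
3. *Let $A$ be a compositum of finitely many nontrivial subadditive extensions of $E$ of one type. Then $E=k(a_{V'}(w)^e)$ and $A=k(w^{e'})$ for some $w$, $V'$ and $e'\mid e$, where $k(w^e)/E$ is subadditive of that type.*

*Proof.* The overgroups of $\mu_e$ are the groups $W\rtimes\mu_e$, and $a_V=a_{a_W(V)}\circ a_W$. This gives (1). In (2) we may assume $B'=k(z'^e)$ and $a_W(z)=a_{W'}(z')$. Then $s$ is a separable $\mathbb F_Q$-linear polynomial in $z'$.

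In (3) write the Galois closures as $k(z_i)$ with $a_{V_i}(z_i)=s$. The equations $a_{V_1}(Z_1)=\dots=a_{V_r}(Z_r)$ define a smooth one-dimensional subgroup of $\mathbb G_a^r$, stable under $\mu_e$. After translating each $z_i$ by an element of $V_i$, the point $(z_i)$ is a generic point of the identity component. This component is isomorphic to $\mathbb G_a$. Hence $k(z_1,\dots,z_r)=k(w)$, and the $z_i$ are separable additive polynomials in $w$.

Each $\zeta\in\mu_e$ acts on $w$ by a scalar, and the linear terms show that this scalar is $\zeta$. Thus, after scaling, $s=a_{V'}(w)$ for an $\mathbb F_Q$-space $V'$. Since $A(s)=k(w)$, the group fixing $A$ meets $V'$ trivially. After a translation of $w$ it is some $\mu_{e'}$. ∎

## 3. An upper bound

A *minimal extension* of a subfield $E$ is a subfield $B\supsetneq E$ with no field strictly between them. The minimal extensions of $K$ correspond to the indecomposable left components over $k$.

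**Theorem 3.1.** *There is an absolute constant $C$ such that, for every $m\ge 2$, every subfield has at most $m^C$ minimal extensions of degree $m$ that are not subadditive.*

The exception is necessary: $x^{p^r}-x$ has $(p^r-1)/(p-1)$ left components of degree $p$. Since $f$ can be replaced by a generator of any subfield, it suffices to prove the results of this section for $K$.

### 3.1. Preliminaries

Let $G$ be the group of the Galois closure of $L/K$ and $H$ the subgroup fixing $L$. A *cover* is a $G$-set $G/U$ with $H\subseteq U$. It belongs to the subfield fixed by $U$, which has genus zero. A product of covers is again a cover if it is transitive. We write $\pi_X$ for the permutation character of a $G$-set $X$, and $\langle\chi\rangle_\Gamma$ for the mean of a function $\chi$ on a subgroup $\Gamma$. Thus $\langle\pi_X\rangle_\Gamma$ is the number of $\Gamma$-orbits.

For each place $P$ of $K$ choose a place above it, and let $G_P^v$, for $v>-1$, be its *ramification groups* in the upper numbering. For $v\le0$ this is the inertia group. For a function $\Phi$ of subgroups that vanishes on the trivial group, and for a virtual character $\chi$, put
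$$\int\Phi(\Gamma)=\sum_P\int_{-1}^\infty\Phi(G_P^v)\,dv,\qquad \mathfrak f(\chi)=\int\bigl(\chi(1)-\langle\chi\rangle_\Gamma\bigr).$$
The number $\mathfrak f(\chi)$ is the degree of the Artin conductor. We use two facts from Serre (1979), Chapter VI.

First, the conductor–discriminant formula and the Hurwitz Genus Formula give
$$\mathfrak f(\pi_X)=2g-2+2|X| \tag{1}$$
for a transitive $G$-set $X$ whose field has genus $g$. If the product of the covers $X_1,\dots,X_r$ is transitive, then (1) holds with $g=0$ for all subproducts. So for every multilinear polynomial $\Phi$ over $\mathbb Z$,
$$\mathfrak f\bigl(\Phi(\pi_{X_1},\dots,\pi_{X_r})\bigr)=2\Phi(|X_1|,\dots,|X_r|)-2\Phi(1,\dots,1). \tag{2}$$

Second, local conductors are integers. A nontrivial irreducible representation of the inertia group, of degree $j$, has a single break $v_0$ and conductor $j(1+v_0)$. Hence the left-continuous step function $v\mapsto\langle\pi_X\rangle_{G_P^v}$ jumps only at fractions with denominator at most $|X|$.

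**Lemma 3.2.** *Fewer than $2m$ places of $K$ ramify in some cover of size $m$.*

*Proof.* The inertia group of such a place has at most $m-1$ orbits on that cover, hence at most $(m-1)n/m$ orbits on $G/H$. So the place contributes at least $n/m$ to $\mathfrak f(\pi_{G/H})=2n-2$. ∎

**Lemma 3.3.** *If two nontrivial subadditive extensions of $K$ in $L$ have different types, then both have degree $3$.*

*Proof.* Let $X_1,X_2$ be the covers and $(e_i,\infty_i,0_i)$ the types. Let $M_i=\mathbb C[X_i]/\mathbb C$, of dimension $d_i$. On $V_i$ it is the sum of all nontrivial characters, each occurring once. On $\mu_{e_i}$ it is a multiple of the regular representation.

An irreducible constituent of $M_i$ is induced from $V_i$. Its kernel fixes a field $k(a_W(z_i))$ with $W\ne V_i$, and this field determines the type. Thus $M_1$ and $M_2$ share no constituent, and $X_1\times X_2$ is transitive. Let $\gamma_P$ be the local conductor of $M_1\otimes M_2$ at $P$, divided by $d_1d_2$. By (2) we have $\sum\gamma_P=2$.

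If $\infty_1\ne\infty_2$, then $G_{\infty_1}^{1/e_1}$ acts trivially on $M_2$ and has no invariants in $M_1$. So $\gamma_{\infty_1}\ge1+1/e_1$. Likewise $\gamma_{\infty_2}>1$, a contradiction. Hence $\infty_1=\infty_2=\infty$.

At $0_i$ the inertia group acts through a cyclic group, whose characters occur in $M_i$ at most $d_i/e_i$ times. So $\gamma_{0_i}\ge1-1/e_i$. If $e_1<e_2$, then as before $\gamma_\infty\ge1+1/e_1$, and $\gamma_\infty+\gamma_{0_2}>2$.

It remains that $e_1=e_2=e\ge2$ and $0_1\ne0_2$. Put $d=\max(d_1,d_2)$. The invariants of $G_\infty^{1/e}$ in $M_1\otimes M_2$ have dimension at most $\min(d_1,d_2)$. Hence
$$2\ge 2(1-1/e)+(1+1/e)(1-1/d),$$
that is, $(e+1)(1-1/d)\le2$. Since $e$ divides $d_1$ and $d_2$, this forces $e=d_1=d_2=2$. ∎

### 3.2. Flat covers

**Definition 3.4.** A group $\Gamma$ is *flat* on a set $X$ if it is transitive, or if each of its elements fixes exactly one point or all points. A cover is *flat* if all ramification groups are flat on it.

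For a finite nonempty family $\mathcal Y$ of $\Gamma$-sets of size $m$, let $\pi_{\mathcal Y}$ be the mean of their permutation characters. Put
$$J_\Gamma(\mathcal Y)=\bigl\langle(\pi_{\mathcal Y}-1)^2(m-\pi_{\mathcal Y})\bigr\rangle_\Gamma\ \ge 0 .$$
The idea is that this quantity detects a failure of flatness, while (2) forces its integral to be small.

**Lemma 3.5.** *Let $\Gamma$ be a finite group and $\mathcal X$ a finite nonempty family of $\Gamma$-sets of size $m\ge2$, on none of which $\Gamma$ is flat. Then some subfamily $\mathcal Y$ has $|\mathcal Y|\ge|\mathcal X|/(3m^2)$ and $J_\Gamma(\mathcal Y)\ge2^{-11}/m$.*

*Proof.* We may assume $J_\Gamma(\mathcal X)<2^{-11}/m$. Let $\|\sigma\|=m-\pi_{\mathcal X}(\sigma)$ be the mean number of points moved by $\sigma$. Then $\|\sigma^{-1}\|=\|\sigma\|$ and $\|\sigma\tau\|\le\|\sigma\|+\|\tau\|$.

Call $\sigma$ *exceptional* if $\|\sigma\|>1/8$ and $|\pi_{\mathcal X}(\sigma)-1|>1/8$. The proportion of exceptional elements is less than $1/(4m)$. Let $\theta$ be the proportion of $S=\{\sigma:\|\sigma\|\le1/8\}$ in $\Gamma$. All members of $\mathcal X$ are intransitive, so
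$$2\le\langle\pi_{\mathcal X}\rangle_\Gamma\le 9/8+m\theta+1/4 .$$
Thus $\theta>1/(2m)$, and every translate $\sigma S$ contains an element that is not exceptional. It follows that every $\sigma$ has $\|\sigma\|\le1/4$ or $\|\sigma\|\ge m-5/4\ge3/4$. Therefore $\Gamma_0=\{\sigma:\|\sigma\|\le1/4\}$ is a subgroup, and its index is less than $2m$.

The mean of $m-\langle\pi_X\rangle_{\Gamma_0}$ over $X\in\mathcal X$ is at most $1/4$. So $\Gamma_0$ acts trivially on at least three quarters of the members. For each such $X$ there are a coset $\sigma\Gamma_0$ and an integer $j\notin\{1,m\}$ with $\pi_X=j$ on that coset. Let $\mathcal Y$ consist of the members with the most frequent pair $(\sigma\Gamma_0,j)$. It has the required size, and $J_\Gamma(\mathcal Y)\ge(j-1)^2(m-j)/(2m)\ge1/(2m)$. ∎

**Proposition 3.6.** *Let $\mathcal X$ be a finite nonempty family of covers of size $m\ge2$, repetitions allowed. Let $\delta$ be the proportion of triples in $\mathcal X^3$ whose product is intransitive. If $\delta<m^{-63}$, then some member of $\mathcal X$ is flat.*

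*Proof.* Assume not. For each member $X$ choose $(P,v)$ such that $G_P^v$ is not flat on $X$. A group $\Gamma$ is flat on $X$ exactly if $\langle\pi_X\rangle_\Gamma=1$ or $\langle(\pi_X-1)^2(m-\pi_X)\rangle_\Gamma=0$. This depends only on the numbers of orbits on $X$, $X^2$ and $X^3$. Hence $v$ can be chosen as a nonnegative fraction with denominator at most $m^3$. Moreover $v<2m$ by (1).

By Lemma 3.2 there are at most $4m^8$ such pairs $(P,v)$. We apply Lemma 3.5 to the members with the most frequent pair. This gives a subfamily $\mathcal Y$ of density $\alpha\ge1/(12m^{10})$ with $J_{G_P^v}(\mathcal Y)\ge2^{-11}/m$.

Now $J_\Gamma(\mathcal Y)$ is the mean of $\langle\chi\rangle_\Gamma$ over all $(X,X',Y)\in\mathcal Y^3$, where
$$\chi=(\pi_X-1)(\pi_{X'}-1)(m-\pi_Y).$$
As a function of $v$ it is therefore constant between consecutive fractions with denominator at most $m^3$. These are at least $m^{-6}$ apart. Since $J_\Gamma(\mathcal Y)$ is never negative,
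$$\int J_\Gamma(\mathcal Y)\ge2^{-11}m^{-7}.$$

On the other hand $\chi(1)=0$, so $\int\langle\chi\rangle_\Gamma=-\mathfrak f(\chi)$. By (2) this vanishes if $X\times X'\times Y$ is transitive. In any case $|\chi|\le m^2(m-\pi_Y)$, so it is less than $2m^3$ by (1). Thus $\int J_\Gamma(\mathcal Y)\le2m^3\delta/\alpha^3$. Together this gives $\delta\ge2^{-23}m^{-40}\ge m^{-63}$, a contradiction. ∎

The next lemma is close to the treatment of covers with Frobenius monodromy in Guralnick & Wan (1997).

**Lemma 3.7.** *Let $X_1,X_2,X_3$ be primitive covers of size $m\geq 2$ whose product $X$ is transitive and flat. Then the subfields belonging to the $X_i$ are subadditive over $K$.*

*Proof.* Let $\Omega$ be the Galois closure of the field of $X$, and let $g$ be its genus. The upper numbering is compatible with quotients, so we may replace $G$ by $\mathrm{Gal}(\Omega/K)$, which is faithful on $X$. Put $M=|X|$.

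For a ramification group $\Gamma$, the quotient $(M-\langle\pi_X\rangle_\Gamma)/(M-1)$ equals $1$ if $\Gamma$ is transitive. Otherwise it equals $1-1/|\Gamma|$, by flatness. So (1) gives
$$2+\frac{2g-2}{|G|}=\int\Bigl(1-\frac1{|\Gamma|}\Bigr)\le\frac{\mathfrak f(\pi_X)}{M-1}=2 .$$
Hence $g\le1$, and $g=1$ exactly if no ramification group is transitive.

*Case 1: $g=1$.* Let $\Theta$ be the normal subgroup of translations in $G$. Every other element lies in an inertia group, so it fixes exactly one point of $X$. From $\langle\pi_X\rangle_G=1$ we get $\langle\pi_X\rangle_\Theta=1$, so $\Theta$ is transitive. On each primitive $X_i$ it induces an elementary abelian group of order $m$. Thus $\Theta$ is elementary abelian of rank at least three. This is impossible on an elliptic curve.

*Case 2: $g=0$.* Some inertia group is transitive. Let $I$ be any such group. In a suitable coordinate on $\Omega$ it is a group $W\rtimes\mu_e$ of affine maps, where $W$ is the wild inertia group.

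Suppose that $W$ is intransitive. By flatness $M\equiv1\bmod|W|$. The orbits of $W$ have a common length, which divides both $M$ and $|W|$. So $W=1$ and $I$ is cyclic. But a cyclic group cannot be transitive on $X_1\times X_2$. Hence $W$ is regular on $X$, and $I$ acts on $X$ as it acts on $W$ by affine maps.

Every element of $G$ lies in an inertia group, transitive or not. In both cases a nontrivial element fixes at most one point of $X$. Since $\langle\pi_X\rangle_G=1$, exactly $M-1$ elements have no fixed point. These are the nontrivial elements of $W$, so $W$ is normal in $G$. As $W$ fixes only one place of $\Omega$, we get $G=I$. So the field of $X$ is subadditive over $K$, and Lemma 2.4(1) applies. ∎

### 3.3. Counting minimal extensions

We need one result that depends on the classification of finite simple groups. It is Theorem 1.4 of Liebeck, Pyber & Shalev (2007) together with the remark following it, and is stated in this form in Lucchini, Moscatiello & Spiga (2020).

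**Fact 3.8.** *There is a constant $c_0$ such that every finite group has at most $c_0m^{3/2}$ core-free maximal subgroups of index $m$.*

*Proof of Theorem 3.1.* The extensions in question give primitive covers of size $m$. By Fact 3.8, at most $c_0m^{3/2}$ of them have the same kernel in $G$. Let $\mathcal F$ contain one cover for each kernel that occurs. It suffices to show $|\mathcal F|\le m^{199}$, so assume the contrary.

Let $X\in\mathcal F$. A normal subgroup that acts trivially on a nontrivial irreducible constituent of $\pi_X$ is intransitive, and by primitivity it acts trivially on $X$. So each such constituent determines the kernel, and hence $X$. If $Z$ is transitive and $Z\times X$ is not, then $\pi_Z$ and $\pi_X$ share a nontrivial constituent. For given $Z$ this happens for fewer than $|Z|$ members $X$.

It follows that the product of nine independent random members of $\mathcal F$ is intransitive with probability less than $m^9/|\mathcal F|<m^{-190}$. Let $\mathcal X$ be the family of all transitive products of triples in $\mathcal F^3$. Its members have size $m^3$, and $\delta<2m^{-190}\le(m^3)^{-63}$. By Proposition 3.6 one of them is flat. By Lemma 3.7 its factors are subadditive, a contradiction. ∎

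## 4. Finding decompositions of given degree

### 4.1. The lattice of decompositions

**Theorem 4.1.** *There is an absolute constant $c$ with the following property. Let $\mathcal P$ be the set of intersections of at most $c$ fields $P_\Psi$ with $\Psi$ irreducible over $F(x)$, so that $|\mathcal P|\le n^c$. Then every subfield $E$ defined over $F$ has the form*
$$E=k(\ell\circ y),\qquad y\in F(x),\quad k(y)\in\mathcal P,\quad \ell\in F[x]\text{ subadditive}.$$
*If $E\notin\mathcal P$, then all nontrivial subadditive extensions of $E$ in $L$ have the same type.*

*Proof.* Call a subfield *small* if all its subadditive extensions in $L$ have rank at most two.

*Claim 1. A small subfield is an intersection of $c$ fields $P_\psi$ with $\psi$ irreducible over $L$.*

By Lemma 3.2 its minimal subadditive extensions of degree $m$ fall into at most $4m^3$ types. By Lemma 2.4(3), those of one type belong to affine hyperplanes in a space of dimension at most two over $\mathbb F_m$. So there are at most $m^3$ of each type. With Theorem 3.1, the total number of minimal extensions of degree $m$ is at most $m^{c-2}$, for a suitable absolute integer $c$.

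Now we use the argument of Mann (1996). Let $U\subseteq G$ be the group fixing the subfield, and choose $\sigma_1,\dots,\sigma_c\in U$ at random. The probability that they lie in a common maximal subgroup of $U$ containing $H$ is at most $\sum_{m\ge2}m^{-2}<1$. So $U=\langle H,\sigma_1,\dots,\sigma_c\rangle$ for some choice. The field fixed by $H$ and $\sigma_i$ is $P_\psi$, where $\psi$ is the minimal polynomial of $\sigma_i(x)$ over $L$. This proves the claim.

*Claim 2. Every subfield $E$ has a small subadditive extension $E'$ in $L$.*

If $E$ is small, take $E'=E$. Otherwise choose a subadditive extension $B/E$ in $L$ of rank at least three whose degree is maximal for its type. Let $E'$ be an intermediate field such that $B/E'$ has rank two. By Lemma 3.3 every nontrivial subadditive extension $B'/E'$ in $L$ has the type of $B/E'$. By Lemma 2.4(2) and the maximality of $B$, its rank is at most two. This proves the claim.

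Now let $E$ be defined over $F$, and let $E''$ be the intersection of the conjugates of $E'$ under $\mathrm{Gal}(k/F)$. The conjugates of $P_\psi$ intersect in $P_\Psi$, where $\Psi$ is the irreducible factor over $F(x)$ divisible by $\psi$. So $E''\in\mathcal P$, and $E''/E$ is subadditive by Lemma 2.4(1).

Suppose that $E''=k(z^e)\ne E$. The pole of $z^e$ is the only place of $E''$ that is wildly ramified over $E$. If $e>1$, the zero of $z^e$ is the only unramified place over $0$. These places are therefore defined over $F$. After an affine change of $z$, linear if $e>1$, we have $y=z^e\in F(x)$. The polynomial $\ell_V$ is monic and vanishes at zero, so it is determined by $E$ and $y$. Hence it lies in $F[x]$.

Finally, if $E$ is small, then $E=E''\in\mathcal P$. So a field $E\notin\mathcal P$ has a subadditive extension of degree at least eight, and Lemma 3.3 applies. ∎

### 4.2. The algorithm

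Now let $F=\mathbb F_q$, and let $\varphi$ be the $q$th power map on $k$.

**Theorem 4.2.** *Given $f\in\mathbb F_q(x)$ of degree $n$ and a divisor $d$ of $n$, one can compute the number of decompositions $(g,h)$ with $\deg h=d$, and find one if it exists, in time $(n\log q)^{O(1)}$. The algorithm is deterministic if $f$ is a polynomial or $p\le n$, and of Las Vegas type otherwise.*

Randomness is needed only for factoring. Univariate and bivariate polynomials can be factored in expected polynomial time, and deterministically in polynomial time if $p\le n$ (von zur Gathen & Kaltofen 1985). Polynomials with $p>n$ are covered by Kozen & Landau (1989).

The subadditive part is linear algebra, as in Giesbrecht (1998) and von zur Gathen et al. (2021).

**Lemma 4.3.** *Let $M$ be a finite $\mathbb F_Q$-space with a bijective semilinear map $\varphi$. In time $|M|^{O(1)}$ one can count the $\varphi$-stable subspaces of a given size, and find one if it exists.*

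*Proof.* Let $F_0\subseteq\mathbb F_Q$ be the field of scalars commuting with $\varphi$, and let $r=[\mathbb F_Q:F_0]$. Decompose $M$ into primary components under $F_0[t]$, where $t$ acts as $\varphi^r$. Stable subspaces decompose accordingly.

The component of an irreducible polynomial $u\ne t$ is a module over the cyclic algebra generated by $\mathbb F_Q$ and $\varphi$ over $R=F_0[t]/(u^i)$, for some $i$. This is an Azumaya algebra over a finite local ring, hence the ring of $r\times r$ matrices over $R$. So the stable subspaces of the component correspond to the submodules of an $R$-module. Its type $\lambda$ is read off from the kernels of the powers of $u(\varphi^r)$.

Put $\rho=|F_0|^{\deg u}$. A submodule of length $l$ gives a subspace of size $\rho^{rl}$. By Birkhoff's formula (see Butler 1994) the number of submodules of type $\nu\subseteq\lambda$ is
$$\prod_{j\ge1}\rho^{\nu'_{j+1}(\lambda'_j-\nu'_j)}\binom{\lambda'_j-\nu'_{j+1}}{\nu'_j-\nu'_{j+1}}_{\rho},$$
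where primes denote conjugate partitions. For all components together there are at most $|M|$ choices of types. To find a subspace, compute a composition series of each component by exhaustive search, and add up terms of suitable lengths. ∎

**Algorithm 4.4** (Finding a right component of given degree).

Input: $f\in F(x)$ with $f'\ne0$, and a divisor $d$ of $n$.
Output: A right component of degree $d$, or "none".

1. Factor the numerator of $f(X)-f(x)$ over $F$, and compute a generator $y_0\in F(x)$ for each field in $\mathcal P$. If some $y_0$ has degree $d$, return it.
2. For each $y_0$ with $d/\deg y_0=p^j>1$, compute $g_0$ with $f=g_0\circ y_0$. Do Steps 3 and 4 for each divisor $e$ of $p^j-1$, each ramification point $b_\infty\in\mathbb P^1(F)$ of $g_0$, and each $b_0\in\mathbb P^1(F)\setminus\{b_\infty\}$ lying over a branch point of $g_0$. If $e=1$, use instead one arbitrary $b_0\ne b_\infty$.
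3. Let $y=\lambda\circ y_0$, where $\lambda\in F(x)$ has degree one, pole $b_\infty$ and zero $b_0$. Write $f=g\circ y$ and compute
$$T=\{v\in k: g((z+v)^e)=g(z^e)\}.$$
4. If $T$ has a $\varphi$-stable $\mathbb F_p(\mu_e)$-subspace $V$ of size $p^j$, return $\ell_V\circ y$.
5. Return "none".

*Proof of Theorem 4.2, first part.* The set $T$ is a $\varphi$-stable $\mathbb F_p(\mu_e)$-space. We have $f\in k(\ell_V\circ y)$ exactly if $V\subseteq T$, and $\ell_V\in F[x]$ exactly if $V$ is $\varphi$-stable. So every returned function is correct.

Conversely, consider the function $y$ of Theorem 4.1 for a right component of degree $d$, and suppose that $\ell\ne x$. By the description of its pole and zero, $y$ occurs in Step 3 up to a scalar factor, or up to an affine map if $e=1$. Such a change only rescales $V$. So a component is found whenever one exists.

Step 1 takes polynomial time by Lemma 2.2. For each $y_0$ there are $O(n^4)$ choices in Step 2. The set $T$ consists of the roots of a polynomial in $v$ of degree at most $n^2$, namely the gcd of the coefficients of the numerator of $g((z+v)^e)-g(z^e)$. An additive automorphism of $T$ has order at most $|T|$, so $T$ lies in an extension of $F$ of degree at most $n^2$. Step 4 is Lemma 4.3. ∎

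### 4.3. Counting

*Proof of Theorem 4.2, second part.* Run the algorithm without stopping. For each triple $(y,e,T)$ with $|T|\ge p^j$, put $Z=k(\ell_T\circ y)$ and let $\tau$ be the type of $k(y)/Z$. For each pair $(Z,\tau)$ that occurs, let $A$ be the compositum of all fields $k(y)$ giving this pair. Let $\mathcal A(Z,\tau)$ be the set of subfields $E$ defined over $F$ with $Z\subseteq E\subseteq A$ and $[L:E]=d$.

By Lemma 2.4(3) we can write $Z=k(a_V(w)^e)$ and $A=k(w^{e'})$. For $E\in\mathcal A(Z,\tau)$ the degree $[E:Z]$ is a power of $p$ less than $|V|$. So the group fixing $E$ is the stabilizer of an affine subspace of $V$ of positive dimension. It contains $\mu_{e'}$, so this subspace contains $0$ if $e'>1$.

*Claim. Every subfield $E\notin\mathcal P$ that is defined over $F$ and has $[L:E]=d$ lies in exactly one set $\mathcal A(Z,\tau)$.*

It lies in one by the first part. Whenever it lies in $\mathcal A(Z,\tau)$, we can write $E=k(s^e)$ with $s=a_W(w)$ and $0\ne W\subseteq V$, after translating $w$ if $e'=1$. By Theorem 4.1 the type of $k(w^e)/E$ depends only on $E$. So $E$ determines $e$, and it determines $s$ up to an affine map, linear if $e>1$.

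Put $V'=a_W(V)$, so that $a_V(w)=a_{V'}(s)$. This element is an affine function of $a_T(z)$, where $z^e=y$. By the definition of $T$, no nonzero translation of $a_T(z)$ preserves $f$. Hence $V'$ is the group of *all* translations of $s$ that preserve $f$. Thus $E$ determines $Z=k(a_{V'}(s)^e)$ and $\tau$, which proves the claim.

The required number is therefore
$$\#\{E\in\mathcal P:[L:E]=d\}+\sum_{(Z,\tau)}\#\bigl(\mathcal A(Z,\tau)\setminus\mathcal P\bigr).$$
The members of $\mathcal P$ can be tested one by one, so it remains to compute $\#\mathcal A(Z,\tau)$.

The quotient $e/e'$ is the part of $[A:Z]$ prime to $p$. Choose a generator $y_A\in F(x)$ of $A$ with its pole over the place $\infty$ of $\tau$. If $e'>1$, let its zero be the unique place over $0$ with ramification index $e/e'$. Compute $\ell\in F[x]$ with $Z=k(\ell(y_A))$. Normalize it so that $\ell(y_A)$ vanishes at the place $0$ if $e>1$, and so that $\ell(0)=0$ if $e=1$.

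The root set $Y$ of $\ell(x^{e'})$ is then the image of $V$ under an affine map. The members of $\mathcal A(Z,\tau)$ correspond bijectively to the $\varphi$-stable affine $\mathbb F_Q$-subspaces of $Y$ of size $|Y|\,d/[L:Z]$, which are required to contain $0$ if $e'>1$ or $e=1$. With this requirement Lemma 4.3 counts them directly. Without it, they correspond to the stable linear subspaces of the span of $Y\times\{1\}$ in $k\times\mathbb F_Q$ that are not contained in $k\times\{0\}$. These are counted by two applications of Lemma 4.3. ∎

### 4.4. All decompositions

**Corollary 4.5.** *Let $f\in F(x)$ have degree $n$ and $f'\neq 0$.*

1. *If $p\nmid m$, then $f$ has at most $m^{C+2}$ decompositions $(g,h)$ with $\deg g=m$, regardless of $n$.*
2. *If $p\nmid n$, in particular in characteristic zero, then $f$ has at most $n^{C+3}$ decompositions into any number of components of degree at least two.*
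3. *If $F=\mathbb F_{p^t}$, then $f$ has $n^{O(t)}$ right components. The decompositions with any prescribed sequence of degrees can be counted, and one can be found, in expected time $n^{O(t)}(\log p)^{O(1)}$.*

*Proof.* There are at most $m^2$ ordered factorizations of $m$ into factors greater than one. By Theorem 3.1 each belongs to at most $m^C$ towers of minimal extensions starting at $K$. This gives (1). A maximal chain from $K$ to $L$ has at most $n$ subchains with these ends, which gives (2).

For (3), there are $p^{tj}\le n^t$ monic additive polynomials of degree $p^j\le n$ over $F$. Trying all of them in Step 4, for all $d$, lists all subfields defined over $F$. Chains in this list are counted by dynamic programming. ∎

The dependence on $t$ cannot be avoided, since $x^{p^t}-x$ has at least $p^{\lfloor t^2/4\rfloor}$ right components over $\mathbb F_{p^t}$.

## 5. Three components

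Every subfield defined over $F$ is an intersection of at most $\log_2n$ fields $P_\Psi$ with $\Psi$ irreducible over $F(x)$. So decompositions with any prescribed degrees can be counted in time $n^{O(\log n)}(\log q)^{O(1)}$. We show that this is almost optimal. The Exponential Time Hypothesis (ETH) implies that satisfiability of 3-CNF formulas with $N$ clauses cannot be decided in time $2^{o(N)}$ (Impagliazzo, Paturi & Zane 2001).

**Theorem 5.1.** *Fix a prime $p$ and $0<\varepsilon<1$, and assume ETH. Then no algorithm counts the decompositions $f=g_1\circ g_2\circ g_3$ with given degrees in time $n^{(\log n)^{1-\varepsilon}}$, where $f\in\mathbb F_q[x]$ has degree $n$ and $q\le n$ is a power of $p$.*

The proof passes from formulas to matrix equations, then to subspaces, and finally to polynomials.

### 5.1. Matrices and subspaces

**Lemma 5.2.** *Fix $\eta>0$. From a 3-CNF formula with $N$ clauses one can compute in polynomial time a system of $(\log N)^{O(1)}$ equations of the forms $Z=XY$, $Z=X+Y$ and $Z=C$, in unknown $r\times r$ matrices with constants $C$ over $\mathbb F_p$ and $r=O(N^{1/2+\eta})$. Over any field of characteristic $p$, the system is solvable exactly if the formula is satisfiable.*

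*Proof.* Fix a large power $b$ of two, and let $\nu$ be minimal with $b^{2\nu}\ge3N$. Put $I=\{0,\dots,b-1\}^\nu$, and give each occurrence of a literal its own position in $I\times I$. Let $\sigma$ permute the occurrences of each variable cyclically, and let $\tau$ permute the three positions of each clause cyclically. Let $B$ be the matrix with entry $1$ at the positive literals and $0$ elsewhere. Write $\odot$ for the entrywise product. The formula is satisfiable exactly if
$$X=\sigma X,\qquad Y=X-B,\qquad Y\odot\tau Y\odot\tau^2Y=0$$
is solvable. Indeed, given a solution, set a variable true if its entry is $1$.

We pad all matrices with zeros to the index set $\{0,\dots,3b-1\}^\nu$. The padding is enforced by multiplying with a constant projection. Then $r=(3b)^\nu$ is of the required size. It remains to compute $\odot$, $\sigma$ and $\tau$ with $\nu^{O(1)}$ matrix sums and products.

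For $\odot$ we use the spheres of Behrend (1946). Any linear map on $3b\times3b$ matrices is a sum of maps $Z\mapsto CZC'$, so its $\nu$th tensor power costs $O(\nu)$ operations. For each integer $0\le l\le\nu b^2$, keep only the columns $a\in I$ of $X$ and $Y$ with $|a|^2=l$. Move the entry $(x,a)$ of $X$ to $(x,x+a)$, and that of $Y$ to $(x+a,x+2a)$. Then multiply the two matrices.

On a sphere, $a'+a''=2a$ implies $a'=a''=a$. So for $|a|^2=l$ the product has the entry $X_{x,a}Y_{x,a}$ at $(x,x+2a)$. Move these entries back, discard all others, and sum over $l$.

Any permutation of $\{0,1\}^j$ is a product of $2j-1$ permutations, each of which exchanges some pairs differing in one fixed bit (Beneš 1965). On $I\times I$ such a factor has the form $X\mapsto X+C\odot(X'-X)$, where $C$ is constant and $X'$ is the product of $X$ with a permutation matrix. ∎

**Lemma 5.3.** *From such a system with $t$ equations one can compute an integer $a$ and linear maps $\rho_0,\dots,\rho_{s-1}$ on a space $D$, without common kernel and defined over $\mathbb F_p$. Here $s=O(t)$, all dimensions are $O(tr)$, and the target of $\rho_0$ has dimension $2a$. Over any field $\kappa\supseteq\mathbb F_p$, the system is solvable exactly if some subspace $S\subseteq D$ satisfies*
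$$\dim S=\dim\rho_0S=2a,\qquad \sum_{i\ge1}\dim\rho_iS\le(s-1)a .$$

*Proof.* Let $U=\kappa^r$. Take a copy $D_X$ of $U^2$ for each unknown $X$, and one further space for each equation:

- for $Z=XY$, the space $U^3$ with maps sending $(u,v,w)$ to $(u,v)\in D_Y$, $(v,w)\in D_X$ and $(u,w)\in D_Z$;
- for $Z=X+Y$, the space $U^3$ with maps to $(u,v)\in D_X$, $(u,w)\in D_Y$ and $(u,v+w)\in D_Z$;
- for $Z=C$, the space $U$ with the map $u\mapsto(u,Cu)\in D_Z$.

Let $D_0$ be the direct sum of all these spaces. Let the operators $A_j$ on $D_0$ be these maps together with the projections onto the summands. Let $\rho:D_0\to\kappa^a$ take the first $U$-coordinate of each summand. A subspace that is stable under all $A_j$ and is mapped isomorphically onto $\kappa^a$ by $\rho$ is a direct sum of graphs. Such a subspace exists exactly if the system is solvable.

Put $D=D_0\oplus D_0$ and $\rho_0=\rho\oplus\rho$. The other maps $D\to D_0$ come in pairs, which send $(u,w)$ to
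$$(u,\,w),\qquad (u,\,u+w),\qquad (w,\,u+w),\qquad (u,\,w+A_ju)\ \text{ for all } j.$$
Each pair is jointly injective, so it contributes at least $2a$ to the sum. Equality for the first three pairs means $S=S_0\oplus S_0$ with $\dim S_0=a$. Equality for the others then means $A_jS_0\subseteq S_0$. ∎

### 5.2. From subspaces to polynomials

**Lemma 5.4.** *Let $\kappa$ have $Q=p^s$ elements, with $s\ge2$. Let $T=T_0\oplus\dots\oplus T_{s-1}$ be a $\kappa$-space and $D\subseteq T$ a nonzero subspace. In time $|T|^{O(1)}$ one can compute a polynomial $f\in\mathbb F_q[x]$ of degree $n$, with $q\le n\le2|T|^4$, such that the following holds for $i\le\dim D$ and $j\le\dim T$. The decompositions $(g_1,g_2,g_3)$ with $\deg g_1=|T|/Q^j$ and $\deg g_3=Q^i$ correspond bijectively to the pairs of subspaces $S\subseteq S'$, where $S\subseteq D$ has dimension $i$, and $S'=\bigoplus_l(S'\cap T_l)$ has dimension $j$.*

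*Proof.* Let $R=\max\dim T_l$ and $q=Q^R$, and let $\mathbb F_Q=\mathbb F_p(\theta)\subset k$. The solutions of $v^q=\theta^{p^l}v$ form an $\mathbb F_Q$-space of dimension $R$. On the direct sum of these $s$ eigenspaces, $\varphi$ generates a field isomorphic to $\kappa$. Using this field of scalars, embed $T_l$ linearly in the $l$th eigenspace.

Then the $\varphi$-stable subgroups of $T\subset k$ are its $\kappa$-subspaces. Those that are also stable under multiplication by $\mathbb F_Q$ are the direct sums of subspaces of the $T_l$. All of $T$ lies in the extension of $\mathbb F_q$ of degree $Q-1$. Choose a prime $m$ with $|T|<m\le2|T|$, and put
$$u=x+a_D(x)^m,\qquad f=a_T(u)^{Q-1}\in\mathbb F_q[x].$$

*Claim. The polynomial $u$ is indecomposable over $k$.*

Let $u=g\circ h$ with polynomials of degree at least two. If $m\mid\deg g$, expanding $g^{1/m}$ at infinity shows that the polynomial part of $u^{1/m}$ lies in $k[h]$. This part is $a_D$, so $x=u-a_D^m\in k[h]$, which is absurd. Otherwise $\deg g$ is a power of $p$ and $m\mid\deg h$. Then $\deg g'\le\deg g-2$, so $\deg u'<\deg u-m$. This contradicts $\deg u'=\deg u-|D|$ and proves the claim.

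The field $M=k(u)$ is Galois over $K$ with group $T\rtimes\mathbb F_Q^\times$. Let $E_0\subseteq E_1$ be the subfields of a decomposition with the given degrees.

Since $[E_0M:M]\le|T|<\deg u$, the claim gives $E_0\subseteq M$. So $E_0$ is the fixed field of the stabilizer of an affine $\mathbb F_Q$-subspace $v+S'$ of $T$. It is defined over $\mathbb F_q$ exactly if $v+S'$ is $\varphi$-stable. As $1$ is not an eigenvalue of $\varphi$, this means that $S'$ is $\varphi$-stable and $v\in S'$.

Since $[L:E_1]<\deg u$, the claim also gives $E_1M=L$. So $L/E_1$ is Galois, and its group is a $p$-group acting on $u$ by translations. It therefore consists of translations $x\mapsto x+v$ for which $u(x+v)-u(x)$ is constant. This holds exactly for $v\in D$, and then the constant is $v$. Thus $E_1=k(a_S(x))$ for a $\varphi$-stable subgroup $S\subseteq D$.

Conversely all such $S$ and $S'$ give subfields defined over $\mathbb F_q$, and $E_0\subseteq E_1$ is equivalent to $S\subseteq S'$. ∎

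*Proof of Theorem 5.1.* Assume that such an algorithm exists. Given a formula, apply Lemmas 5.2 and 5.3, and let $\kappa$ have $Q=p^s$ elements. For $l\ge1$ let $T_l$ be the target of $\rho_l$. For $j=0,\dots,2a$ in turn, let $T_0=\kappa^{2a+j}$ contain the target of $\rho_0$, and embed $D$ in $T$ by the maps $\rho_l$. By Lemma 5.4 the algorithm yields
$$N_j(y)=\sum_{S\subseteq S',\ \dim S=2a}y^{\dim S'} .$$
(Only the top coefficient involves a component of degree one, and it is a Gaussian binomial coefficient.)

Let $H_i(y)=\sum_l\binom il_Qy^l$ be the Rogers–Szegő polynomials. Sorting the $S$ by $i=2a-\dim\rho_0S$ and summing over $S'\cap T_0$ gives
$$N_j=\sum_{i=0}^{2a}H_{i+j}\,y^{2a-i}\,\Pi_i .$$
Here $\Pi_i$ is the sum of $y^{\dim S_1+\dots+\dim S_{s-1}}$ over all $S$ with this value of $i$ and all subspaces $\rho_lS\subseteq S_l\subseteq T_l$ for $l\ge1$. It does not depend on $j$.

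The Askey–Ismail formula (see Chen, Saad & Sun 2007, equation (3.2)) states that
$$H_{i+j}=\sum_l\binom il_Q\binom jl_Q H_{i-l}H_{j-l}\,(-y)^l\,Q^{l(l-1)/2}\prod_{h=1}^l(1-Q^h).$$
It writes the matrix $(H_{i+j})$ as $\Lambda\Delta\Lambda^{\mathsf T}$, with $\Lambda$ unitriangular and $\Delta$ diagonal and invertible over $\mathbb Q(y)$. So we can solve for $\Pi_0$. By Lemma 5.3 the formula is satisfiable exactly if $\Pi_0$ has a nonzero term of degree at most $(s-1)a$.

There are $N^{O(1)}$ calls, each with $\log n=O(t^3r)=O(N^{1/2+2\eta})$. Choose $\eta$ with $(1/2+2\eta)(2-\varepsilon)<1$. Then the total time is $2^{o(N)}$, contrary to ETH. ∎

Two questions are not answered here. One is the least admissible constant $c$ in Theorem 4.1. The other is whether the mere existence of a decomposition into three components of given degrees can be decided in polynomial time when $[\mathbb F_q:\mathbb F_p]$ is unbounded.
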